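\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\def\pg{\mbox{\rm PG}}
\def\gf{\mbox{\rm GF}}
\def\W{\mbox{\rm W}}
\def\Q{\mbox{\rm Q}}
\def\O{\mathcal{O}}
\def\C{\mathcal{C}}
\def\ord{\mathop{\rm ord}\nolimits}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conjecture}[theo]{Conjecture}

\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill $\square$\medskip}

\begin{document}

\title{On the size of partial ovoids of the symplectic quadrangle of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a partial ovoid of $\W(3,p)$, $p$ an odd prime, has at most $(1-10^{-8})p^2$ points,
so that Tallini's bound $p^2-p+1$ is not asymptotically sharp. For arbitrary odd $q$ we obtain the
bound $q^2-10^{-5}q^{3/2}$. We apply these results to related generalized quadrangles and to
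extraspecial groups.
\end{abstract}

{\bf keywords:} partial ovoids, generalized quadrangles, lemma of tangents

{\bf MSC (2020)}: 51E12, 51E20, 51E21, 51E23, 11G20.

\section{Introduction}

Let $\perp$ be a symplectic polarity of the projective space $\pg(3,q)$. A line $L$ is
{\it totally isotropic} if $L=L^\perp$, and {\it hyperbolic} otherwise. The points and the totally
isotropic lines form the generalized quadrangle $\W(3,q)$. A {\it partial ovoid} of $\W(3,q)$ is a
set having at most one point on each totally isotropic line. It has at most $q^2+1$ points, and it
is called an {\it ovoid} in case of equality.

The existence of ovoids depends only on the characteristic, see \cite[3.2.1 and 3.4.1]{PT}.

\begin{theo}
$\W(3,q)$ has an ovoid if and only if $q$ is even.
\end{theo}

For odd $q$ one therefore asks for the size of the largest partial ovoid. The following bound was
obtained by Tallini \cite{Tallini}, in the dual setting.

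\begin{theo}\label{th:tallini}
A partial ovoid of $\W(3,q)$, $q$ odd, has at most $q^2-q+1$ points.
\end{theo}

The known examples are much smaller. Tallini found partial ovoids of size $2q+1$, and examples of
size about $q^{3/2}/3$ were constructed in \cite{CDPS} for odd squares $q$ not divisible by $3$.
Improving the upper bound is part of \cite[Problem 3.2.11]{Smaldore}. To our knowledge,
Theorem~\ref{th:tallini} is still the best published bound (see the table in \cite{CDPS}). It leaves
open whether a partial ovoid can have $(1-o(1))q^2$ points for odd $q$, that is, whether ovoids
exist at least approximately.

In this paper we answer this question in the negative for prime fields: a partial ovoid of
$\W(3,p)$, $p$ an odd prime, has at most $(1-10^{-8})p^2$ points. For the other odd $q$ we do not
settle the question, but we raise the term $q$ in Tallini's bound to a constant times $q^{3/2}$.
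The constants have not been optimized.

We show that most plane sections of a large partial ovoid are close to a conic through the pole of
the plane, and that these conics cannot fit together. The first step is modelled on Segre's lemma of
tangents and his envelope of an arc \cite{Segre}, and on Voloch's treatment of this envelope over
prime fields \cite{Voloch}. Our plane sections are not arcs. Segre's lemma was adapted to sets with
long secants by Blokhuis, Seress and Wilbrink \cite{BSW}, and to sets with both tangents and long
secants by Ball and Csajb\'ok \cite{BC}. The resulting tangent functions have poles, which we remove
by an auxiliary polynomial, in the manner of the error locator used in \cite{PS}. The last section
contains applications.

\section{The main result}

From now on $q$ is odd, and {\it rational} means defined over $\gf(q)$. For a point set $S$ in a
plane $\pg(2,q)$ put
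\[
t(S)=q+2-|S|,\qquad E(S)=\sum_{L:\ |L\cap S|\geq 3}(|L\cap S|-2)^2 ,
\]
where $L$ runs over lines of the plane.

Let $\O$ be a partial ovoid of $\W(3,q)$ of size $q^2+1-\delta$. For a plane $\pi$ we write
$t(\pi)=t(\O\cap\pi)$ and $E(\pi)=E(\O\cap\pi)$. The $q+1$ lines of $\pi$ through the pole
$\pi^\perp$ are totally isotropic, so $t(\pi)\geq 1$.

\begin{lemma}\label{average}
Over all planes $\pi$ of $\pg(3,q)$, the average of $t(\pi)$ is at most $2+\delta/q$, and the
average of $E(\pi)$ is at most $\delta(1+\delta/q^2)$.
\end{lemma}

\begin{proof}
Put $N=|\O|$. There are $(q+1)(q^2+1)$ planes, and $q^2+q+1$ of them pass through a given point.
So the average of $|\O\cap\pi|$ is at least $Nq/(q^2+1)\geq q-\delta/q$, which gives the first claim.

The hyperbolic lines form $q^2(q^2+1)/2$ pairs $\{L,L^\perp\}$. Every line joining a point of $L$
to a point of $L^\perp$ is totally isotropic, so at most one line of a pair meets $\O$. Let $x$ be
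the number of points of $\O$ on $L\cup L^\perp$. A point lies on $q^2$ hyperbolic lines, and two
points of $\O$ span a hyperbolic line. Summing over the pairs, we get $\sum x=Nq^2$ and
$\sum x(x-1)=N(N-1)$, hence
\[
\sum (x-2)^2=N(N-1)-3Nq^2+2q^2(q^2+1)=\delta(q^2-1+\delta).
\]
As each line lies in $q+1$ planes, $\sum_\pi E(\pi)\leq (q+1)\delta(q^2-1+\delta)$.
\end{proof}

We now work in a single plane. Let $S\subset\pg(2,q)$ be a point set for which $t=t(S)$ and
$E=E(S)$ satisfy
\begin{equation}\label{eq:hyp}
1\leq t\leq q/10^4,\qquad E\leq (q/2000)^2 .
\end{equation}
Fix a rational coordinate vector for each $P\in S$, and denote it also by $P$. Consider the dual
plane over the algebraic closure of $\gf(q)$, with coordinates $u=(u_0,u_1,u_2)$. Let $P^*$ be the
line $u\cdot P=0$, and let $k(u)$ be the number of lines $P^*$, $P\in S$, through $u$. With
$\kappa(u)=\max\{k(u)-2,0\}$ we have $E=\sum_u\kappa(u)^2$.

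Write $u^{(q)}=(u_0^q,u_1^q,u_2^q)$. If $u\in P^*$, then $u^{(q)}\in P^*$, so the cross product
satisfies $u\times u^{(q)}=M_P(u)P$ for a scalar $M_P(u)$. If $v,w$ is a rational basis of $P^*$ and
$u=xv+yw$, then
\begin{equation}\label{eq:moore}
u\times u^{(q)}=(xy^q-x^qy)\,v\times w .
\end{equation}
So $M_P$ is a form of degree $q+1$ on $P^*$, with a simple zero at each rational point. Define on
$P^*$ the homogeneous rational function
\[
T_P(u)=\frac{M_P(u)}{\prod_{Q\in S\setminus\{P\}}u\cdot Q}.
\]
It has degree $t$, and for $u\in P^*$
\begin{equation}\label{eq:order}
\ord_u T_P=\begin{cases}2-k(u)&\text{if $u$ is rational,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
The lemma of tangents takes the following form.

\begin{lemma}\label{tangents}
Let $P,Q\in S$ be distinct and let $v=P\times Q$. If $k(v)=2$, then $T_P(v)=-T_Q(v)\neq 0$.
\end{lemma}

\begin{proof}
We use the identity $v\times w=(w\cdot P)Q-(w\cdot Q)P$. Extend $v$ to a rational basis $v,w$ of
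$P^*$, and put $u=v+yw$. By (\ref{eq:moore}), $M_P(u)=(y-y^q)(w\cdot Q)$, while
$u\cdot Q=y(w\cdot Q)$. So $M_P(u)/(u\cdot Q)$ takes the value $1$ at $v$. If instead $v,w$ is a
rational basis of $Q^*$, then $M_Q(u)=(y^q-y)(w\cdot P)$, and $M_Q(u)/(u\cdot P)$ takes the value
$-1$ at $v$. The remaining factors of $T_P$ and $T_Q$ are the same, and are nonzero at $v$.
\end{proof}

\begin{lemma}\label{glue}
Let $b=\lfloor\sqrt{20E}\rfloor$. There are ternary forms $B\neq 0$ and $A$, of degrees $b$ and
$b+2t$, such that $A=BT_P^2$ on $P^*$ for every $P\in S$.
\end{lemma}

\begin{proof}
We require $B$ to have multiplicity at least $3k(u)-5=3\kappa(u)+1$ at every point $u$ with
$k(u)\geq 3$. At $u$ this imposes $(3\kappa(u)+1)(3\kappa(u)+2)/2\leq 10\kappa(u)^2$ linear
conditions. Since $(b+1)(b+2)/2>10E$, a nonzero $B$ exists.

By (\ref{eq:order}), $F_P=BT_P^2$ has no poles, so it is a form of degree $b+2t$ on $P^*$. It
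vanishes to order at least $k(u)-1$ at each $u\in P^*$ with $k(u)\geq 3$. By Lemma~\ref{tangents},
$F_P$ and $F_Q$ agree at $P\times Q$ if $k(P\times Q)=2$.

We construct $A$ one line at a time. Suppose that $A=F_{P_i}$ on $P_i^*$ for $i=1,\dots,r$, and let
$P$ be a further point of $S$. Let $u\in P^*$ lie on exactly $j\geq1$ of the lines $P_i^*$. We claim
that $F_P-A$ vanishes on $P^*$ to order at least $j$ at $u$. This is clear if $k(u)=2$. If
$k(u)\geq 3$, then $A$ vanishes to order at least $k(u)-1\geq j$ along $j$ distinct lines through
$u$. A nonzero binary form of degree less than $j$ cannot vanish on all of them, so $A$ has
multiplicity at least $j$ at $u$, and the claim follows.

Hence $F_P-A=H\prod_{i=1}^r(u\cdot P_i)$ on $P^*$ for some form $H$, possibly zero. Extend $H$ to a
ternary form and replace $A$ by $A+H\prod_{i=1}^r(u\cdot P_i)$.
\end{proof}

Let $S'$ be the set of those $P\in S$ for which $B$ does not vanish identically on $P^*$, and put
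$\Delta=2b+2t$. Then $|S\setminus S'|\leq b$, and (\ref{eq:hyp}) gives
\begin{equation}\label{eq:numbers}
b\leq 0.0023q,\qquad \Delta\leq 0.0048q,\qquad |S'|\geq 0.9976q .
\end{equation}
Divide $A$ and $B$ by their greatest common divisor. So from now on $A$ and $B$ are coprime,
$\deg B\leq b$ and $\deg AB\leq\Delta$. For $P\in S'$ we still have $A=BT_P^2$ on $P^*$, and $P^*$
is not a component of $AB$. Write
\[
AB=\Omega\,\Theta^2,\qquad \text{$\Omega$ squarefree},\qquad e=\deg\Omega\leq\Delta .
\]
We identify a form with the curve that it defines, and write $I_u$ for intersection multiplicity at
$u$. For $P\in S'$ we have $\Omega\Theta^2=(BT_P)^2$ on $P^*$, so $I_u(\Omega,P^*)$ is even for every
$u$. The next lemma depends on $q$ being odd.

\begin{lemma}\label{nonsquare}
The form $\Omega$ is not constant.
\end{lemma}

\begin{proof}
Otherwise we may take $\Omega=1$. Then for each $P\in S'$ we have $\Theta=\epsilon_PBT_P$ on $P^*$,
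with $\epsilon_P=\pm1$. At least $|S'|^2/2-|S'|$ ordered pairs $(P,Q)$ of distinct points of $S'$
satisfy $\epsilon_P=\epsilon_Q$. For such a pair put $v=P\times Q$. By Lemma~\ref{tangents}, either
$k(v)\geq 3$, or $k(v)=2$ and $B(v)=0$. The first case accounts for at most
$\sum_{k(u)\geq3}k(u)(k(u)-1)\leq 6E$ pairs, and the second for at most $b|S'|$. So
$|S'|(|S'|/2-1-b)\leq 6E$, contradicting (\ref{eq:hyp}) and (\ref{eq:numbers}).
\end{proof}

Call a point $u$ {\it ordinary} if it is a rational nonsingular point of $\Omega$, $k(u)=1$, and the
tangent to $\Omega$ at $u$ is a line $P^*$ with $P\in S'$.

\begin{lemma}\label{component}
Some absolutely irreducible component $\Gamma$ of $\Omega$, of degree $d$ say, contains at least
$0.475\,dq$ ordinary points. Moreover, $\Gamma$ is rational and $2\leq d\leq 3t+7E/q$.
\end{lemma}

\begin{proof}
For $u\in\Omega$, let $m(u)$ be the multiplicity of $\Omega$ at $u$, and put
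$c(u)=\sum_{P\in S'}I_u(\Omega,P^*)$. By B\'ezout's theorem, $\sum_u c(u)=e|S'|$. We show that most
of this sum comes from ordinary points.

Each branch $\gamma$ of $\Omega$ belongs to exactly one of the curves $A$ and $B$. Let $i(\gamma)$
be its intersection multiplicity with the other one, and let $i(u)$ be the sum of $i(\gamma)$ over
the branches of $\Omega$ centred at $u$. Since $A$ and $B$ are coprime,
\begin{equation}\label{eq:isum}
\sum_u i(u)\leq e\Delta .
\end{equation}
Suppose that the tangent of a branch $\gamma$ centred at $u$ is $P^*$, with $P\in S'$, and let $j$
be the intersection multiplicity of $\gamma$ and $P^*$. We claim that
\begin{equation}\label{eq:contact}
j\leq i(\gamma)+2+2\kappa(u).
\end{equation}
Let $F\in\{A,B\}$ be the curve containing $\gamma$, and let $G$ be the other one. By
(\ref{eq:order}), $I_u(F,P^*)$ and $I_u(G,P^*)$ differ by at most $2+2\kappa(u)$. Hence
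$I_u(G,P^*)\geq j-2-2\kappa(u)$. Take affine coordinates $x,y$ with origin $u$ in which $P^*$ is
$y=0$, and write $G=G(x,0)+yG_1(x,y)$. Along $\gamma$, the order of $x$ is at least $1$ and the
order of $y$ is $j$. So $i(\gamma)\geq\min\{j,I_u(G,P^*)\}$, and (\ref{eq:contact}) follows.

First let $u$ be a singular point of $\Omega$. There are at most $m(u)$ branches at $u$, and their
multiplicities add up to $m(u)$. A line through $u$ meets a branch with the multiplicity of that
branch, unless it is its tangent. So by (\ref{eq:contact}),
\[
c(u)\leq k(u)m(u)+i(u)+(2+2\kappa(u))m(u)\leq (4+3\kappa(u))m(u)+i(u).
\]
As $\Omega$ is reduced, $\sum m(u)(m(u)-1)\leq e(e-1)$. Over the singular points we therefore have
$\sum m(u)\leq e^2$ and $\sum m(u)^2\leq 2e^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:singular}
\sum_{u\ \rm singular}c(u)\leq 4e^2+3e\sqrt{2E}+\sum_{u\ \rm singular}i(u).
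\end{equation}

Now let $u$ be a nonsingular point of $\Omega$ with $c(u)>0$. Every line $P^*$ through $u$ with
$P\in S'$ meets $\Omega$ at $u$ with even multiplicity, so it is the tangent. Hence there is exactly
one such line $P^*$. It is not a component of $\Omega$, so the component through $u$ is not a line.
The other $k(u)-1$ lines through $u$ come from points of $S\setminus S'$. Each of these at most $b$
lines meets the nonlinear components of $\Omega$ in at most $e$ points, so
\begin{equation}\label{eq:ksum}
\sum (k(u)-1)\leq eb,
\end{equation}
the sum being over the nonsingular points with $c(u)>0$. If $i(u)\geq 1$ or $k(u)\geq 2$, then
(\ref{eq:contact}) gives
\begin{equation}\label{eq:smooth}
c(u)\leq i(u)+2+2(k(u)-1)\leq 3i(u)+4(k(u)-1).
\end{equation}
If $i(u)=0$ and $k(u)=1$, then exactly one of $A$ and $B$ vanishes at $u$, so $\ord_uT_P\neq0$. By
(\ref{eq:order}), $u$ is rational and $\ord_uT_P=1$. Thus $u$ is ordinary, $I_u(A,P^*)=2$, and
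$c(u)=2$.

Let $n$ be the number of ordinary points. Combining (\ref{eq:isum}) and
(\ref{eq:singular})--(\ref{eq:smooth}), we find
\[
e|S'|\leq 2n+4e^2+3e\sqrt{2E}+3e\Delta+4eb .
\]
By (\ref{eq:hyp}) and (\ref{eq:numbers}), it follows that
\[
2n\geq e\left(|S'|-7\Delta-4b-3\sqrt{2E}\right)\geq 0.95\,eq .
\]
Since $e>0$ by Lemma~\ref{nonsquare}, some component $\Gamma$ of degree $d$ contains at least
$0.475\,dq$ ordinary points. It is not a line. It has more than $d^2$ rational points, as
$d\leq\Delta$, so by B\'ezout's theorem it coincides with its Frobenius image and is rational.

Finally, $T_P$ has degree $t$, so by (\ref{eq:order}) the line $P^*$ contains exactly
$t+\sum_{u\in P^*}\kappa(u)$ rational points with $k(u)=1$. Summing over $P\in S$ gives
\[
0.475\,dq\leq t|S|+\sum_u k(u)\kappa(u)\leq t(q+1)+3E,
\]
whence $d\leq 3t+7E/q$.
\end{proof}

We recall two bounds on the number of points of a curve. The first is the Hasse--Weil bound. The
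second is the St\"ohr--Voloch bound \cite[Theorem 2.13]{SV} for the linear system of conics, which
is Frobenius classical under the stated hypothesis; see also \cite{Voloch} and \cite[Chapter 8]{HKT}.

\begin{theo}\label{th:curves}
Let $\Gamma$ be an absolutely irreducible plane curve of degree $d$ over $\gf(q)$, with $M$
nonsingular rational points. Then $M\leq q+1+(d-1)(d-2)\sqrt q$. If $q$ is prime and
$3\leq d<q/2$, then $M\leq 2d(q+5d-10)/5$.
\end{theo}

\begin{cor}\label{conic}
Let $S\subset\pg(2,q)$ satisfy {\rm(\ref{eq:hyp})}. Suppose that $q$ is prime, or that
$3t+7E/q\leq\sqrt q/10$. Then at least $0.95q$ points of $S$ lie on a nondegenerate conic.
\end{cor}

\begin{proof}
Take $\Gamma$ as in Lemma~\ref{component}, and suppose that $d\geq 3$. If $q$ is prime, then
$d\leq 0.0048q$ and Theorem~\ref{th:curves} gives $M<0.41\,dq$. In the other case
$d\leq\sqrt q/10$, and $M\leq d\big((q+1)/3+q/10\big)<0.44\,dq$. Both contradict
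$M\geq0.475\,dq$. So $\Gamma$ is a rational nondegenerate conic, and at least $0.95q$ lines $P^*$
are tangent to it. The corresponding points $P$ lie on the dual conic.
\end{proof}

Now we return to $\W(3,q)$.

\begin{theo}\label{main}
Let $\O$ be a partial ovoid of $\W(3,q)$, $q$ odd. Then
\[
|\O|\leq q^2-10^{-5}q^{3/2}.
\]
If $q$ is prime, then
\[
|\O|\leq (1-10^{-8})\,q^2 .
\]
\end{theo}

\begin{proof}
Put $\eta=10^{-5}\sqrt q$ for the first statement and $\eta=10^{-8}q$ for the second, and suppose
that $|\O|>q^2-\eta q$. By Theorem~\ref{th:tallini}, $|\O|\leq q^2$ and $\eta>1-1/q$. In both cases
it follows that
\[
q>10^7,\qquad 0.99<\eta\leq 10^{-8}q,\qquad \delta<1.001\,\eta q .
\]

Call a plane $\pi$ {\it good} if $t(\pi)\leq 1000\eta$ and $E(\pi)\leq 25\eta q$. By
Lemma~\ref{average}, the averages of $t(\pi)$ and $E(\pi)$ are at most $3.1\eta$ and $1.002\,\eta q$.
So the proportion of planes that are not good is less than $0.0031+0.0401$, and there are at least
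$0.95q^3$ good planes.

For a good plane $\pi$ the set $\O\cap\pi$ satisfies (\ref{eq:hyp}). If $\eta=10^{-5}\sqrt q$, then
also $3t(\pi)+7E(\pi)/q\leq 3175\eta<\sqrt q/10$. So by Corollary~\ref{conic} we can fix, in each
good plane $\pi$, a nondegenerate conic $\C_\pi$ containing at least $0.95q$ points of $\O$. We have
\begin{equation}\label{eq:pole}
\pi^\perp\in\C_\pi .
\end{equation}
Indeed, otherwise at least $(q-1)/2$ secants of $\C_\pi$ pass through $\pi^\perp$. They are totally
isotropic, so each contains a point of $\C_\pi\setminus\O$. This leaves at most $(q+3)/2$ points of
$\O$ on $\C_\pi$, which is too few.

Our aim is to find a quadric containing many of the conics $\C_\pi$. A {\it flag} is a pair
$(\{P,Q\},\sigma)$, where $P$ and $Q$ are distinct points of $\O$ and $\sigma$ is a plane through
them. The flag is {\it good} if $\sigma$ is good and $P,Q\in\C_\sigma$, and {\it bad} otherwise.
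There are fewer than $0.5001q^5$ flags, and each good plane occurs in at least $0.451q^2$ good
flags. So fewer than $0.0717q^5$ flags are bad.

For a plane $\pi$, let $h(\pi)$ be the number of bad flags $(\{P,Q\},\sigma)$ with $P,Q\in\pi$.
Each bad flag is counted for $q+1$ planes $\pi$, so $\sum_\pi h(\pi)<0.072q^6$. Hence fewer than
$0.8q^3$ planes have $h(\pi)>0.09q^3$, and at least $0.15q^3$ good planes have $h(\pi)\leq0.09q^3$.
Together, the latter occur in more than $q^4$ good flags, which exceeds the number of pairs of
points of $\O$. So there are distinct good planes $\pi_1,\pi_2$ with $h(\pi_i)\leq 0.09q^3$ whose
conics $\C_1,\C_2$ have two common points $X_1,X_2$. Let $L=X_1X_2=\pi_1\cap\pi_2$.

Let $Y$ be one of the $q-1$ points of $L\setminus\{X_1,X_2\}$. At least $(q-1)/2$ secants of $\C_i$
pass through $Y$, and at most $0.05q+1$ points of $\C_i$ are not in $\O$. So there are at least
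$0.449q$ secants $L_i\neq L$ of $\C_i$ through $Y$ that meet $\C_i$ in two points of $\O$. Distinct
choices of $(Y,L_1,L_2)$ give distinct planes $\sigma=\langle L_1,L_2\rangle$, since
$L_i=\sigma\cap\pi_i$. In this way we obtain more than $0.2q^3$ planes $\sigma$. For at most
$h(\pi_1)+h(\pi_2)\leq 0.18q^3$ of them, one of the two flags $(L_i\cap\C_i,\sigma)$ is bad. Hence
there is a set $\Sigma$ of more than $0.02q^3$ good planes $\sigma$ such that $\C_\sigma$ contains
four distinct points, two on $\C_1$ and two on $\C_2$.

For $\sigma\in\Sigma$, the conic $\C_\sigma$ contains at least $0.95q-4>0.9q$ points of $\O$ outside
$\pi_1\cup\pi_2$. Since $|\O|\leq q^2$, some point $P_0\in\O\setminus(\pi_1\cup\pi_2)$ lies on
$\C_\sigma$ for more than $0.018q^2$ planes $\sigma\in\Sigma$.

Any nine points of $\pg(3,q)$ lie on a quadric. Let $\mathcal Q$ be a quadric through $X_1$, $X_2$,
$P_0$, three further points of $\C_1$, and three further points of $\C_2$. A quadric containing five
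points of a nondegenerate conic contains the conic, so $\C_1\cup\C_2\subset\mathcal Q$. For the same
reason $\C_\sigma\subset\mathcal Q$ whenever $\sigma\in\Sigma$ and $P_0\in\C_\sigma$. For these
planes, $\sigma^\perp\in\mathcal Q$ by (\ref{eq:pole}), and $\sigma^\perp\in P_0^\perp$.

So the plane $P_0^\perp$ has more than $0.018q^2>2q+1$ points on $\mathcal Q$, and is therefore
contained in $\mathcal Q$. Thus $\mathcal Q$ is a union of at most two planes. As it contains $\C_1$
and $\C_2$, these planes are $\pi_1$ and $\pi_2$. This is impossible, because
$P_0\in\mathcal Q\setminus(\pi_1\cup\pi_2)$.
\end{proof}

Primality of $q$ is used only in Corollary~\ref{conic}, and that corollary does not hold for all odd
$q$ under (\ref{eq:hyp}) alone. If $q$ is a large odd square, then $\pg(2,q)$ has complete arcs of
size $q-\sqrt q+1$, see \cite{FHT}. Such an arc has $t=\sqrt q+1$ and $E=0$, and it has at most
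$(q+3)/2$ points on any conic. So for square $q$ a saving of order $q^2$ needs a further argument.
We expect much more to be true, for all odd $q$.

\begin{conjecture}
The largest partial ovoid of $\W(3,q)$, $q$ odd, has $o(q^2)$ points.
\end{conjecture}

\section{An application}

A {\it generalized quadrangle} of order $(s,t)$ is a point-line geometry with $s+1$ points on each
line and $t+1$ lines on each point, in which two points lie on at most one line, and a point off a
line $L$ is collinear with exactly one point of $L$. A {\it partial ovoid} is a set of pairwise
non-collinear points, and a {\it partial spread} is a set of pairwise disjoint lines. Both have at
most $st+1$ elements, and are called {\it ovoids} and {\it spreads} in case of equality.

Two well-known quadrangles are obtained from $\W(3,q)$. Its dual is the parabolic quadric $\Q(4,q)$,
see \cite[3.2.1]{PT}. Its {\it Payne derivation} with respect to a point $X$ has as points the
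points outside $X^\perp$, and as lines the totally isotropic lines not through $X$ together with the
hyperbolic lines through $X$. For odd $q$ this is the Ahrens--Szekeres quadrangle ${\rm AS}(q)$, of
order $(q-1,q+1)$. The following is found in \cite[Section 3.4]{PT}.

\begin{theo}
If $q$ is odd, then $\Q(4,q)$ has no spread and ${\rm AS}(q)$ has no ovoid.
\end{theo}

A partial spread of $\Q(4,q)$ is a partial ovoid of the dual quadrangle. Two points of ${\rm AS}(q)$
that are collinear in $\W(3,q)$ remain collinear in ${\rm AS}(q)$, so a partial ovoid of
${\rm AS}(q)$ is also one of $\W(3,q)$. Theorem~\ref{main} therefore applies to both.

\begin{cor}
Let $q$ be odd. A partial spread of $\Q(4,q)$ and a partial ovoid of ${\rm AS}(q)$ have at most
$q^2-10^{-5}q^{3/2}$ elements. If $q$ is prime, they have at most $(1-10^{-8})q^2$ elements.
\end{cor}

The prime case also has a meaning in group theory. For a finite group $G$, let $\omega(G)$ be the
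largest number of pairwise non-commuting elements. If $G$ is covered by $r$ abelian subgroups, then
$\omega(G)\leq r$. For extraspecial groups, Chin proved the following.

\begin{theo}[\cite{Chin}]
Let $G$ be an extraspecial group of order $p^{2n+1}$, $p$ an odd prime. Then
$np+1\leq\omega(G)\leq (p(p-1)^n-2)/(p-2)$.
\end{theo}

For $n=2$ the upper bound equals $p^2+1$. In this case the commutator induces a nondegenerate
alternating form on $G/Z(G)\cong\gf(p)^4$, and the maximal abelian subgroups correspond to the lines
of $\W(3,p)$. Since $\W(3,p)$ has a spread, the least number of abelian subgroups covering $G$ is
$p^2+1$. Pairwise non-commuting elements give distinct and pairwise non-collinear points of
$\W(3,p)$. So by Theorem~\ref{main} the two invariants differ by a constant factor.

\begin{cor}
If $G$ is an extraspecial group of order $p^5$, $p$ an odd prime, then
$\omega(G)\leq(1-10^{-8})p^2$.
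\end{cor}

\end{document}
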